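\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
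\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Differential operators on spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebra of global differential operators on an arbitrary complex spherical variety $X$ is finitely generated and left and right Noetherian. The variety may be singular and need not be affine or complete. We first show that the algebra of regular functions on the cotangent bundle of the smooth locus of $X$ is finitely generated and that its spectrum has symplectic singularities. This extends to all spherical varieties the statement conjectured by Ginzburg and Kazhdan for the basic affine space. We then show that every homogeneous element of this algebra is the symbol of a global differential operator. As a further application, the projectivized tangent bundle of a smooth projective spherical variety is a Mori dream space.
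\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal irreducible complex algebraic variety and let $\cD(X)$ be the algebra of global differential operators on~$X$, filtered by order. Taking principal symbols embeds $\gr\cD(X)$ into the \textit{algebra of symbols}
\[
S(X)=\CC[T^*X_\reg]=\bigoplus_{k\ge0}H^0(X_\reg,\Sym^k\cT_{X_\reg}).
\]
For smooth affine $X$ this embedding is an isomorphism, and so $\cD(X)$ is finitely generated and Noetherian. Both properties fail already for the cone over a smooth plane cubic~\cite{BGG}. A basic problem is to decide for which singular or nonaffine varieties they survive.

Many of the known positive answers involve a large group of symmetries. Toric varieties were treated by Musson~\cite{Mu1,Mu2}. For a flag variety, $\cD(X)$ is a quotient of an enveloping algebra~\cite{BoB}, and Levasseur and Stafford proved the same for the classical determinantal varieties~\cite{LS1}. For the basic affine space $G/U$, where $U$ is a maximal unipotent subgroup of a semisimple group~$G$, the algebra $\cD(G/U)$ is Noetherian and finitely generated by \cite{BBP,LS2}. Each of these proofs rests on an explicit supply of operators that is special to the case at hand.

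All the varieties just listed are \textit{spherical}: they are normal, and a connected reductive group $G$ acts on them so that a Borel subgroup has an open orbit. The $G$-invariant operators on such varieties, and the operators tangent to the boundary of a toroidal completion, are well understood thanks to Knop~\cite{Kn2}. They form only a small part of $\cD(X)$ in general. As far as we know, finite generation and the Noetherian property of the whole algebra have remained open for spherical varieties, even for affine ones.

We settle both questions. Our main result, Theorem~\ref{thm_main}, states that for every spherical variety $X$ one has $\gr\cD(X)=S(X)$ and the algebra $\cD(X)$ is finitely generated and left and right Noetherian. The same holds for operators acting on any reflexive sheaf of rank one.

The commutative half of this result has its own history. Ginzburg and Riche proved that $S(G/U)$ is finitely generated~\cite{GR}, and Ginzburg and Kazhdan conjectured that its spectrum has symplectic singularities~\cite{GK}. The conjecture was proved by Jia in type~$\mathsf A$~\cite{Ji} and by Gannon in general~\cite{Ga}. Fu and Liu approached it through birational geometry and extended it to quasi-affine horospherical homogeneous spaces~\cite{FL}. In Theorem~\ref{thm_symbols} we prove that, for every spherical~$X$, the algebra $S(X)$ is finitely generated and $\Spec S(X)$ is a symplectic variety birational to $T^*X_\reg$. For smooth projective $X$ we also find that the projectivized tangent bundle is a Mori dream space, which is due to Hausen and S\"u\ss{} in the toric case~\cite{HS}.

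The proof produces no explicit operators. It uses the moment map of the logarithmic cotangent bundle of a toroidal completion, whose geometry was worked out by Knop~\cite{Kn1,Kn2}. This map is projective, and the components of its general fibers are toric. We show that it carries a relative log Fano structure. The key point is that the divisors of $T^*X_\reg$ which are missing from the logarithmic cotangent bundle do not dominate the image of the moment map. They can therefore be extracted without losing the log Fano property, and then the finite generation theorem of~\cite{BCHM} applies. To lift symbols to operators, we enlarge the cotangent bundle to a terminal symplectic variety and quantize its smooth locus by \cite{BK,Lo1}. Quantizing terminalizations is a technique from the theory of conical symplectic singularities; see \cite{BPW,Lo2}.

The results that we quote are stated in \S\,\ref{sec_prelim}. The logarithmic moment map is studied in \S\,\ref{sec_moment} and the algebra of symbols in \S\,\ref{sec_symbols}. In \S\,\ref{sec_lift} we prove a lifting theorem for symbols, which does not use sphericity. The two parts are combined in \S\,\ref{sec_main}.

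\section{Preliminaries}\label{sec_prelim}

\subsection{Notation and conventions}

The ground field is $\CC$, and varieties are irreducible. The smooth locus of $X$ is denoted by $X_\reg$. For smooth $X$, we write $\cT_X$ for the tangent sheaf and $\omega$ for the standard symplectic form on $T^*X$. The group $\Gm$ scales the fibers of $T^*X$. Weights are normalized so that functions linear on the fibers have weight~$1$. Then $\omega$ has weight $1$, and the Poisson bracket lowers weights by~$1$.

For singularities of pairs we follow~\cite{KM}. The boundary of a klt pair is an effective $\QQ$-divisor. The \textit{log discrepancy} of a divisorial valuation $v$ with respect to a pair $(Z,\Delta)$, that is, the discrepancy plus one, is denoted by $a(v,\Delta)$.

\subsection{Differential operators and their symbols}

Let $X$ be a normal variety and let $\cL$ be a reflexive sheaf of rank one on~$X$. We denote by $\cD(X,\cL)$ the algebra of global differential operators on the line bundle $\cL|_{X_\reg}$. Principal symbols define an embedding $\gr\cD(X,\cL)\subset S(X)$. Neither side changes if a closed subset of codimension $\ge2$ is removed from~$X$.

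The sheaf of differential operators of order $\le k$ on $X$ in the sense of Grothendieck is dual to a coherent sheaf, hence reflexive. Therefore $\cD(X,\cO_X)=\cD(X)$ as filtered algebras.

\subsection{Symplectic varieties}

A normal variety $Y$ is called \textit{symplectic} if $Y_\reg$ carries a symplectic form that extends regularly to some, and hence any, resolution of~$Y$; see~\cite{Bea}.

\begin{theorem}\label{thm_sympl}
Let $Y$ be a normal variety with a symplectic form on $Y_\reg$.
\begin{enumerate}
\item $Y$ is symplectic if and only if it has canonical singularities. In this case $Y$ is Gorenstein and has rational singularities.
\item If $Y$ has terminal singularities, then $Y\setminus Y_\reg$ has codimension $\ge4$.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Thm.~6]{Na1}. Part (b) is proved in~\cite{Na2} and also follows from \cite[Thm.~2.3]{Ka}.

\subsection{Results from the minimal model program}

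Given Weil divisors $L_1,\dots,L_s$ on a normal variety~$Z$, put
\[
R(Z;L_1,\dots,L_s)=\bigoplus_{m\in\ZZ_{\ge0}^s}H^0(Z,m_1L_1+\dots+m_sL_s).
\]
A \textit{birational contraction} is a birational map whose inverse contracts no divisor. We use the following standard consequences of \cite[Cor.~1.1.1, 1.1.9, 1.4.2, 1.4.3]{BCHM}.

\begin{theorem}\label{thm_mmp}
Let $Z\to M$ be a projective surjective morphism of normal varieties with $M$ affine.
\begin{enumerate}
\item Let $(Z,\Delta)$ be a klt pair and let $v_1,\dots,v_k$ be exceptional divisorial valuations with $a(v_i,\Delta)<1$. Then there is a projective birational morphism $Z'\to Z$, with $Z'$ normal and $\QQ$-factorial, whose exceptional prime divisors are exactly $v_1,\dots,v_k$.
\item Suppose that $Z$ is $\QQ$-factorial, $(Z,\Delta)$ is klt, and $-(K_Z+\Delta)$ is nef and big over~$M$. Then every algebra $R(Z;L_1,\dots,L_s)$ is finitely generated. If $L$ is big over~$M$, then $Z^c=\Proj R(Z;L)$ is normal, the map $Z\dashrightarrow Z^c$ is a birational contraction, and the pushforward of $L$ is an ample $\QQ$-Cartier divisor with the same section algebra.
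\item Suppose that $Z$ is smooth and $Z\to M$ is birational. Then a finite sequence of $K$-negative divisorial contractions and flips over $M$ leads from $Z$ to a terminal variety whose canonical divisor is nef over~$M$.
\end{enumerate}
\end{theorem}

\subsection{Twisted differential operators and quantizations}\label{ssec_tdo}

Let $X$ be a smooth variety. A \textit{sheaf of twisted differential operators} (TDO) on $X$ is a sheaf of algebras $\cA$ with an exhaustive filtration $0=\cA_{-1}\subset\cA_0\subset\cdots$ and an isomorphism of graded Poisson algebras $\gr\cA\simeq\Sym\cT_X$. We need three facts from \cite[\S\,2]{BB}.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item A TDO $\cA$ is determined up to isomorphism by a class $c(\cA)$ in the complex vector space $\mathbb H^2(X,\Omega_X^{\ge1})$. The class $c(\cL)$ of the sheaf of differential operators on a line bundle $\cL$ is additive in~$\cL$.
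\item The opposite sheaf of algebras, with the symbol map multiplied by $(-1)^k$ in order~$k$, is a TDO of class $c(\cO(K_X))-c(\cA)$.
\item Let $g_{ij}$ be transition functions of $\cL$ and let $\lambda\in\CC$. Regluing $\cA$ by the automorphisms $a\mapsto g_{ij}^\lambda ag_{ij}^{-\lambda}$ adds $\pm\lambda c(\cL)$ to its class, where the sign depends only on the gluing conventions.
\end{enumerate}

Now let $V$ be a smooth variety with a $\Gm$-action and a symplectic form of weight~$1$. A \textit{graded quantization} of $V$ is a Zariski sheaf $\cQ$ of flat, $\hbar$-adically complete and separated $\CC[[\hbar]]$-algebras with the following data. First, there is an isomorphism $\cQ/\hbar\cQ\simeq\cO_V$ under which $\hbar^{-1}[\cdot\,,\cdot]$ induces the Poisson bracket. Second, the $\Gm$-action lifts to~$\cQ$, with $\hbar$ of weight~$1$, and is rational modulo every power of~$\hbar$. The quantization is \textit{even} if it has a $\Gm$-equivariant antiautomorphism $\sigma$ such that $\sigma(\hbar)=-\hbar$ and $\sigma$ is the identity modulo~$\hbar$.

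\begin{theorem}[{\cite[Thm.~1.8]{BK}, \cite[\S\,2.3]{Lo1}}]\label{thm_quant}
If $H^1(V,\cO_V)=H^2(V,\cO_V)=0$, then $V$ has an even graded quantization.
\end{theorem}

This is the quantization with period zero. In~\cite{Lo1} all weights are doubled, which makes no difference.

\section{The logarithmic moment map}\label{sec_moment}

In \S\S\,\ref{sec_moment} and~\ref{sec_symbols}, $G$ is a connected reductive group with Lie algebra $\fg$, and $X$ is a spherical $G$-variety of dimension $n$ with open $G$-orbit~$O$. The geometry in this section is essentially due to Knop~\cite{Kn1,Kn2}. We give short proofs of the statements in the form in which they will be used.

\subsection{Toroidal completions}

A spherical variety is \textit{toroidal} if every prime divisor that is stable under a Borel subgroup and contains a $G$-orbit is $G$-stable. We recall some facts from \cite[\S\,2]{BiB} and \cite[\S\S\,29--30]{Tim}. The orbit $O$ has a smooth projective toroidal embedding~$\overline X$. For any such embedding, the boundary $\partial=\overline X\setminus O$ is a divisor with simple normal crossings, and the action map
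\begin{equation}\label{eqn_action}
\fg\otimes\cO_{\overline X}\to\cT_{\overline X}(-\log\partial)
\end{equation}
is surjective. The closures of the nonopen $G$-orbits are the irreducible components of intersections of boundary divisors. Blowing up one of them gives another smooth projective toroidal embedding.

Let $X^\circ\subset X$ be the union of all $G$-orbits of codimension $\le1$. As $X$ is normal and has finitely many orbits, $X^\circ$ is smooth and open, and its complement has codimension $\ge2$.

\begin{lemma}\label{lemma_completion}
The embedding $\overline X$ can be chosen to contain $X^\circ$ as an open subset.
\end{lemma}

\begin{proof}
Each $G$-stable prime divisor in $X$ defines a $G$-invariant valuation, whose center on $\overline X$ is an orbit closure. After finitely many blowups of such centers, all these valuations are divisors on~$\overline X$; see \cite[Lemma~2.45]{KM}. Then the equivariant birational map $X^\circ\dashrightarrow\overline X$ is a local isomorphism at the generic point of every orbit, hence at every point. So it is an open embedding.
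\end{proof}

We fix such an $\overline X$ and let $\partial_1,\dots,\partial_l$ be the components of~$\partial$, numbered so that $\partial_1,\dots,\partial_k$ are those meeting~$X^\circ$.

\subsection{The logarithmic cotangent bundle}

Let $\pi\colon\Omega\to\overline X$ be the vector bundle whose sections are the $1$-forms with logarithmic poles along~$\partial$. Put $D_i=\pi^{-1}(\partial_i)$ and $D=\sum D_i$, so that $\Omega\setminus D=T^*O$. By a \textit{stratum} of $D$ we mean an irreducible component of an intersection of one or more of the~$D_i$.

Choose local coordinates $x_1,\dots,x_n$ on $\overline X$ in which $\partial=\{x_1\cdots x_s=0\}$. With the corresponding fiber coordinates $\eta_j$ on~$\Omega$, one has
\[
\omega=\sum_{j\le s}d\eta_j\wedge\frac{dx_j}{x_j}+\sum_{j>s}d\eta_j\wedge dx_j.
\]
Consequently,
\begin{equation}\label{eqn_CY}
\Div(\omega^n)=-D\quad\text{and}\quad K_\Omega+D\sim0.
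\end{equation}

Dualizing~(\ref{eqn_action}) embeds $\Omega$ into $\overline X\times\fg^*$ as a closed subvariety. The second projection $\mu\colon\Omega\to\fg^*$ is a projective morphism extending the moment map of~$T^*O$. Let $\kappa\colon\fg^*\to\Spec\CC[\fg^*]^G$ be the quotient morphism.

\begin{lemma}\label{lemma_closed}
Let $Z\subset\overline X$ be a closed $G$-orbit of codimension $r$ and put $\Omega_Z=\pi^{-1}(Z)$. Then $\dim\mu(\Omega_Z)=2n-r$ and $\dim\kappa\mu(\Omega_Z)=r$.
\end{lemma}

\begin{proof}
Take $z\in Z$. Its stabilizer $P$ is a parabolic subgroup; let $\fp_u$ be the Lie algebra of its unipotent radical. Exactly $r$ boundary divisors pass through~$z$, and $P$ acts on their normal lines via characters $\chi_1,\dots,\chi_r$. The kernel of~(\ref{eqn_action}) at $z$ is the common kernel of $d\chi_1,\dots,d\chi_r$ in~$\fp$. It has codimension $n$ in~$\fg$, so the $d\chi_j$ are linearly independent. Identify $\fg^*$ with $\fg$ by a nondegenerate invariant symmetric form. Passing to annihilators, we get $\mu(\pi^{-1}(z))=\fa+\fp_u$, where $\fa$ is an $r$-dimensional subspace in the center of a Levi subalgebra of~$\fp$. Thus $\mu|_{\Omega_Z}$ is the natural map
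\[
G\times_P(\fa+\fp_u)\to\fg.
\]

For $a\in\fa$ and $u\in\fp_u$ one has $\kappa(a+u)=\kappa(a)$. Since $\kappa$ is finite on a Cartan subalgebra, $\dim\kappa\mu(\Omega_Z)=r$.

By Richardson's theorem~\cite{Ri}, there is $e\in\fp_u$ with $\dim Ge=2\dim\fp_u$. As $\kappa(a)=\kappa(0)$ only for $a=0$, the preimage of $Ge$ in $\Omega_Z$ lies in $G\times_P\fp_u$, which also has dimension $2\dim\fp_u$. Hence the fiber over $e$ is finite and nonempty, and $\dim\mu(\Omega_Z)=\dim\Omega_Z=2n-r$.
\end{proof}

\subsection{General fibers}

Put $M=\Spec\CC[\Omega]$. This is a normal affine variety, finite over $\mu(\Omega)$. The natural morphism $\varphi\colon\Omega\to M$ is projective and surjective with connected fibers.

\begin{proposition}\label{prop_fibers}
The morphism $\varphi$ has the following properties.
\begin{enumerate}
\item Every stratum of $D$ maps onto~$M$.
\item A general fiber $F$ is a smooth projective toric variety with open orbit $F\setminus D$.
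\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ and $r$ be as in Lemma~\ref{lemma_closed}. Put $d=\dim\overline{\kappa\mu(\Omega)}$ and $e=2n-\dim\mu(\Omega)$. The lemma gives
\begin{equation}\label{eqn_ineq}
e\le r\le d.
\end{equation}

Take a general point $\xi\in\mu(\Omega)$. By generic smoothness, the fiber $\mu^{-1}(\xi)$ is smooth of pure dimension $e$ and $D$ cuts out a divisor with simple normal crossings on it. For the same reason, the differential of $\kappa\mu$ has rank $d$ at every point $\alpha\in\mu^{-1}(\xi)\setminus D$.

Let $C$ be the identity component of the center of the stabilizer~$G_\xi$. It acts on $\mu^{-1}(\xi)$. For $f\in\CC[\fg^*]^G$, the element $d_\xi f\in\fg$ lies in the Lie algebra of $G_\xi$ and is fixed by~$G_\xi$, so it lies in the Lie algebra of~$C$. By the definition of a moment map, the Hamiltonian vector field of $\mu^*f$ agrees at $\alpha$, up to sign, with the vector field of~$d_\xi f$. These Hamiltonian vectors span a space of dimension~$d$. Therefore $d\le\dim C\alpha\le e$, and~(\ref{eqn_ineq}) yields $d=e=r$.

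(a) We have obtained $\dim\varphi(\Omega_Z)=2n-r=\dim M$, hence $\varphi(\Omega_Z)=M$. This holds for every closed orbit~$Z$, and every stratum of $D$ contains some~$\Omega_Z$.

(b) A general fiber $F$ of $\varphi$ is a connected component of $\mu^{-1}(\xi)$ for general~$\xi$. All $C$-orbits in $F\setminus D$ are open, so there is only one. As $C$ is commutative, $F\setminus D$ is a principal homogeneous space for a quotient $\overline C\simeq\Gm^i\times\mathbb G_a^j$ of $C$ acting on~$F$. By~(\ref{eqn_CY}) and adjunction, $K_F+D|_F\sim0$. Thus $F\setminus D$ has logarithmic Kodaira dimension~$0$, which forces $j=0$.
\end{proof}

\begin{corollary}\label{crl_ample}
There is a linear equivalence $D_+\sim H+E$ on~$\Omega$, where $D_+=\sum_{i=1}^l a_iD_i$ with all $a_i\in\ZZ_{>0}$, the divisors $H$ and $E$ are effective and contain no stratum of~$D$, and $H$ is ample.
\end{corollary}

\begin{proof}
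A projective toric variety has an effective ample divisor whose support is the whole toric boundary. After a generically finite base change, the components of $D$ in the geometric generic fiber of $\varphi$ correspond bijectively to those in a general fiber. Ampleness is an open condition, so by Proposition~\ref{prop_fibers}(b) the geometric generic fiber has an effective ample divisor with support~$D$. The Galois group of $\CC(M)$ permutes transitively the components lying over a given~$D_i$. Summing the Galois conjugates, we get a divisor $D_+=\sum a_iD_i$ with all $a_i>0$ that is ample on the generic fiber.

Choose a very ample effective divisor $H$ on $\Omega$ containing no stratum. After replacing $D_+$ by a multiple, the sheaf $\cO(D_+-H)$ is globally generated on the generic fiber. Since $M$ is affine, its sections on the generic fiber are spanned over $\CC(M)$ by sections on~$\Omega$. Every stratum meets the generic fiber by Proposition~\ref{prop_fibers}(a). Hence some nonzero section on $\Omega$ vanishes identically on none of the finitely many strata. Let $E$ be its divisor.
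\end{proof}

\section{The algebra of symbols}\label{sec_symbols}

\subsection{Divisors of the cotangent bundle over the boundary}

For $i=1,\dots,k$, let $v_i$ be the valuation of the field $\CC(\Omega)=\CC(T^*X^\circ)$ defined by the preimage of $\partial_i$ in~$T^*X^\circ$. The prime divisors of $T^*X^\circ$ are those of $T^*O$ together with $v_1,\dots,v_k$.

\begin{lemma}\label{lemma_vertical}
The valuations $v_1,\dots,v_k$ have the following properties.
\begin{enumerate}
\item Each $v_i$ is exceptional over $\Omega$ and satisfies $a(v_i,D)=1$.
\item There is a nonzero function $h\in\CC[M]$ with $v_i(h)>0$ for all~$i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Taking the residue of a logarithmic $1$-form along $\partial_i$ defines a nonzero regular function $\rho_i$ on~$D_i$. Regular $1$-forms have zero residue. So the natural birational morphism $T^*X^\circ\to\Omega$ maps the divisor $v_i$ into the subset $\{\rho_i=0\}\subset D_i$, which has codimension $2$ in~$\Omega$. By~(\ref{eqn_CY}), the number $a(v_i,D)-1$ is the order of $\omega^n$ along~$v_i$. It is zero because $\omega$ is symplectic on~$T^*X^\circ$.

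(b) The morphism $D_i\to M$ is projective, and it is surjective by Proposition~\ref{prop_fibers}(a). Hence $\CC[M]\subset\CC[D_i]$ is a finite extension of domains. An integral equation of least degree for $\rho_i$ has a nonzero constant term $h_i\in\CC[M]$, and $h_i\in\rho_i\CC[D_i]$. Thus $h_i$ vanishes on the center of~$v_i$. Take $h=h_1\cdots h_k$.
\end{proof}

\subsection{A relative log Fano model}

\begin{proposition}\label{prop_model}
There is a projective birational morphism $\psi\colon\Omega'\to\Omega$, with $\Omega'$ normal and $\QQ$-factorial, such that:
\begin{enumerate}
\item the exceptional prime divisors of $\psi$ are exactly $v_1,\dots,v_k$;
\item there is a klt pair $(\Omega',\Delta')$ with $-(K_{\Omega'}+\Delta')$ nef and big over~$M$;
\item there is a klt pair $(\Omega',\Gamma')$ with $K_{\Omega'}+\Gamma'\sim_\QQ0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $D_+,H,E$ from Corollary~\ref{crl_ample} and $h$ from Lemma~\ref{lemma_vertical}. For rational numbers $0<\varepsilon\le\delta$, consider the following $\QQ$-divisors on~$\Omega$:
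\[
\Delta=D-\varepsilon D_++\varepsilon E+\delta\Div(h),\qquad\Gamma=\Delta+\varepsilon H.
\]
They are effective for small~$\varepsilon$. By~(\ref{eqn_CY}), one has $K_\Omega+\Gamma\sim_\QQ0$ and $-(K_\Omega+\Delta)\sim_\QQ\varepsilon H$.

The effective divisor $\Theta=\Div(h)+E+H$ contains no stratum of~$D$; for $\Div(h)$ this follows from Proposition~\ref{prop_fibers}(a). Fix a log resolution of $(\Omega,D+\Theta)$, and let $w$ run over its exceptional divisors and the strict transforms of the components of $D+\Theta$. As $D$ has simple normal crossings, $a(w,D)\ge0$. If $a(w,D)=0$, then the center of $w$ is a stratum, so $w(\Theta)=0$ and $w(D_+)>0$. Choose $\delta$ so small that $\delta w(\Theta)<a(w,D)$ whenever $a(w,D)>0$. Then in all cases
\[
a(w,\Gamma)\ge a(w,D)-\delta w(\Theta)+\varepsilon w(D_+)>0.
\]
Hence $(\Omega,\Gamma)$ and $(\Omega,\Delta)$ are klt.

Now choose $\varepsilon$ so small that, in addition, $\varepsilon v_i(D_+)<\delta$ for all~$i$. Lemma~\ref{lemma_vertical} gives
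\[
a(v_i,\Delta)=1+\varepsilon v_i(D_+)-\varepsilon v_i(E)-\delta v_i(h)<1.
\]
By Theorem~\ref{thm_mmp}(a), there is a morphism $\psi$ satisfying~(a). Define $\Delta'$ by $K_{\Omega'}+\Delta'=\psi^*(K_\Omega+\Delta)$. The coefficient of $v_i$ in $\Delta'$ is $1-a(v_i,\Delta)>0$, so $\Delta'$ is effective and $(\Omega',\Delta')$ is klt. As $-(K_{\Omega'}+\Delta')\sim_\QQ\varepsilon\psi^*H$, we get~(b). For~(c), take $\Gamma'=\Delta'+\varepsilon\psi^*H$, so that $K_{\Omega'}+\Gamma'=\psi^*(K_\Omega+\Gamma)$.
\end{proof}

\subsection{Finite generation and singularities}

\begin{theorem}\label{thm_symbols}
Let $X$ be a spherical variety.
\begin{enumerate}
\item The algebra $S(X)$ is finitely generated. More generally, so is the algebra
\[
\bigoplus_{m\in\ZZ^s}\ \bigoplus_{j\ge0}H^0\bigl(X_\reg,\Sym^j\cT_{X_\reg}\otimes\cO(m_1L_1+\dots+m_sL_s)\bigr)
\]
for any Weil divisors $L_1,\dots,L_s$ on~$X$.
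\item The natural morphism from $T^*X_\reg$ to $Y=\Spec S(X)$ is birational, and the form $\omega$ makes $Y$ a symplectic variety.
\end{enumerate}
\end{theorem}

\begin{proof}
We may replace $X$ by~$X^\circ$. Let $D'_+$ be the strict transform of $D_+$ on~$\Omega'$. By Proposition~\ref{prop_model}(a), the normal varieties $\Omega'\setminus\operatorname{Supp}D'_+$ and $T^*X^\circ$ have the same prime divisors, regarded as valuations. Therefore
\begin{equation}\label{eqn_union}
S(X)=\bigcup_{m\ge0}H^0(\Omega',mD'_+)\subset\CC(\Omega).
\end{equation}

(a) By~(\ref{eqn_union}), $S(X)$ is a quotient of $R(\Omega';D'_+)$. The latter algebra is finitely generated by Proposition~\ref{prop_model}(b) and Theorem~\ref{thm_mmp}(b). For the second claim, pull $L_i$ back to $T^*X^\circ$ and let $L'_i$ be the corresponding divisor on~$\Omega'$. In the same way, the algebra in question is a quotient of $R(\Omega';D'_+,L'_1,-L'_1,\dots,L'_s,-L'_s)$.

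(b) The divisors $D'_+$ and $\psi^*D_+$ differ by a combination of the~$v_i$, and these do not dominate $M$ by Lemma~\ref{lemma_vertical}(b). Hence $D'_+$ is big over~$M$. Let $\Omega'\dashrightarrow\Omega^c=\Proj R(\Omega';D'_+)$ be the birational contraction from Theorem~\ref{thm_mmp}(b) and let $D^c_+$ be the pushforward of~$D'_+$. This is an effective ample divisor on a variety projective over~$M$. So its complement is affine, and by~(\ref{eqn_union}) this complement is~$Y$. In particular, $Y$ is normal and birational to~$T^*X^\circ$.

Every prime divisor of $Y$ is a prime divisor of $\Omega'$ not contained in~$D'_+$, and hence a prime divisor of~$T^*X^\circ$. Thus $\omega$ is regular and nondegenerate at all points of codimension one in~$Y$, and so on all of~$Y_\reg$. In particular, $K_Y\sim0$.

Let $\Gamma^c$ be the pushforward of~$\Gamma'$. By Proposition~\ref{prop_model}(c), there is a rational $m$-canonical form with divisor $-m\Gamma'$ on $\Omega'$ for some $m>0$. Its divisor on $\Omega^c$ is~$-m\Gamma^c$. The log discrepancies of both pairs are computed from this one form, so $(\Omega^c,\Gamma^c)$ is klt. As $\Gamma^c$ is effective and $K_Y$ is Cartier, $Y$ has canonical singularities. It remains to apply Theorem~\ref{thm_sympl}(a).
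\end{proof}

\begin{corollary}
If $X$ is a smooth projective spherical variety, then the projective bundle $\Proj_X\Sym\cT_X$ has a finitely generated Cox ring, that is, it is a Mori dream space.
\end{corollary}

\begin{proof}
As $X$ is rational, its Picard group is free of finite rank. Let $L_1,\dots,L_s$ represent a basis. For $n\ge2$, the Cox ring is the algebra in Theorem~\ref{thm_symbols}(a). For $n=1$, the projective bundle is~$\PP^1$.
\end{proof}

\section{Lifting symbols to differential operators}\label{sec_lift}

In this section $X$ is any smooth quasi-projective variety of dimension~$n$. We put $W=T^*X$ and make the following assumption.
\begin{itemize}
\item[$(*)$] The algebra $S(X)$ is finitely generated, the morphism $W\to Y=\Spec S(X)$ is birational, and $\omega$ makes $Y$ a symplectic variety.
\end{itemize}

\subsection{A partial completion of the cotangent bundle}

The obstructions to lifting symbols lie in $H^1(W,\cO_W)$, which is often nonzero. We first enlarge $W$ to remove this cohomology.

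\begin{proposition}\label{prop_V}
There is a $\Gm$-equivariant open embedding of $W$ into a smooth variety $V$ such that $\omega$ extends to a symplectic form on~$V$, one has $\CC[V]=S(X)$, and $H^1(V,\cO_V)=H^2(V,\cO_V)=0$.
\end{proposition}

\begin{proof}
Embed $W$ equivariantly into a projective space~$\PP^N$; see~\cite{Su}. Take the closure of $W$ in $\PP^N\times Y$ and resolve its singularities equivariantly without changing~$W$. We get a smooth variety $\overline W\supset W$ that is projective and birational over~$Y$. Since $Y$ has canonical singularities, the canonical divisor $\Div(\omega^n)$ on $\overline W$ is effective and exceptional over~$Y$. It does not meet~$W$.

Apply Theorem~\ref{thm_mmp}(c) to $\overline W\to Y$. At each step the contracted curves are negative against $\Div(\omega^n)$ and hence lie in its support. So each step is an isomorphism on~$W$. Each step is also equivariant, since $\Gm$ is connected. We arrive at a terminal variety $\widetilde Y\supset W$, projective over~$Y$, on which $\Div(\omega^n)$ is effective, exceptional, and nef over~$Y$. This divisor is zero by the negativity lemma \cite[Lemma~3.39]{KM}.

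Put $V=\widetilde Y_\reg$. The form $\omega$ is regular on $V$ because $Y$ is symplectic, and it is nondegenerate because $\omega^n$ has no zeros. Both $Y$ and $\widetilde Y$ have rational singularities and $Y$ is affine. Hence $\CC[\widetilde Y]=S(X)$ and $H^i(\widetilde Y,\cO)=0$ for $i>0$. Finally, $\widetilde Y$ is Cohen--Macaulay, and $\widetilde Y\setminus V$ has codimension $\ge4$ by Theorem~\ref{thm_sympl}(b). So the local cohomology of $\cO$ with support in $\widetilde Y\setminus V$ vanishes in degrees $\le3$, and $H^i(V,\cO)=H^i(\widetilde Y,\cO)$ for $i\le2$.
\end{proof}

\subsection{From quantizations to twisted differential operators}

Let $\cQ$ be a graded quantization of~$V$. For an open subset $U\subset X$, let $\cA_j(U)$ be the space of elements of weight $j$ in $\cQ(T^*U)$. Nonzero functions on $T^*U$ cannot have negative weight. So an element of negative weight is divisible by every power of~$\hbar$, and $\cA_j=0$ for $j<0$. On a $\Gm$-stable affine open subset, every homogeneous function lifts to a homogeneous section of~$\cQ$. This gives exact sequences
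\[
0\to\cA_{j-1}\xrightarrow{\ \hbar\ }\cA_j\to\Sym^j\cT_X\to0.
\]
Thus $\cA(\cQ)=\varinjlim\cA_j$ is a TDO on~$X$.

\begin{lemma}\label{lemma_lift}
For every graded quantization $\cQ$ of $V$ and every $j\ge0$, the symbol map $H^0(X,\cA_j)\to H^0(X,\Sym^j\cT_X)$ is surjective.
\end{lemma}

\begin{proof}
An element $f$ of the target is a function of weight $j$ on~$V$. Since $H^1(V,\cO_V)=0$, the maps $H^0(V,\cQ/\hbar^{m+1})\to H^0(V,\cQ/\hbar^m)$ are surjective. They are maps of rational $\Gm$-modules, so they are surjective in weight~$j$. Hence $f$ lifts to an element of weight $j$ in $H^0(V,\cQ)$, which we restrict to~$W$.
\end{proof}

\begin{lemma}\label{lemma_even}
If $\cQ$ is even, then $c(\cA(\cQ))=\frac12c(\cO(K_X))$.
\end{lemma}

\begin{proof}
The maps $(-1)^j\sigma\colon\cA_j\to\cA_j$ commute with multiplication by~$\hbar$. They define an antiautomorphism of $\cA(\cQ)$ acting on $\Sym^j\cT_X$ by~$(-1)^j$. So $\cA(\cQ)$ is isomorphic to its opposite TDO, and the claim follows from~(T2).
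\end{proof}

\begin{lemma}\label{lemma_twist}
Let $\cQ$ be a graded quantization of~$V$, let $N$ be a divisor on~$X$, and let $\lambda\in\CC$. Then there is a graded quantization $\cQ'$ of $V$ with
\[
c(\cA(\cQ'))=c(\cA(\cQ))+\lambda c(\cO(N)).
\]
\end{lemma}

\begin{proof}
Let $\widetilde N$ be the closure in $V$ of the pullback of $N$ to~$W$. Its components are $\Gm$-stable. By~\cite{Su}, there is a finite cover of $V$ by $\Gm$-stable affine open subsets $V_i$ on which $\widetilde N$ has homogeneous equations~$s_i$. We include in this cover the sets $T^*U_\alpha$, where the $U_\alpha$ are affine open subsets covering $X$ and $s_\alpha$ is an equation of $N$ on~$U_\alpha$.

Lift the homogeneous unit $g_{ij}=s_i/s_j$ to a homogeneous unit $\hat g_{ij}\in\cQ(V_i\cap V_j)$. For $i<j$, put $\phi_{ij}=\exp(\lambda\log\Ad\hat g_{ij})$ and $\phi_{ji}=\phi_{ij}^{-1}$. These are equivariant automorphisms of $\cQ|_{V_i\cap V_j}$, and
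\begin{equation}\label{eqn_first}
\phi_{ij}\equiv1+\lambda\hbar\,g_{ij}^{-1}\{g_{ij},\cdot\}\pmod{\hbar^2}.
\end{equation}
Hence they satisfy the cocycle condition modulo~$\hbar^2$.

Suppose that the cocycle condition holds modulo $\hbar^m$ for some $m\ge2$, and write
\[
\phi_{ij}\phi_{jk}\phi_{ki}\equiv1+\hbar^m\theta_{ijk}\pmod{\hbar^{m+1}}.
\]
Then $(\theta_{ijk})$ is a \v Cech $2$-cocycle of vector fields of weight $-m$ that preserve the Poisson bracket. The contraction of $\theta_{ijk}$ with $\omega$ is a closed $1$-form of weight $1-m\ne0$. By Cartan's formula for the vector field of the $\Gm$-action, it is the differential of a unique function of that weight. So $\theta_{ijk}=\{f_{ijk},\cdot\}$ for a \v Cech $2$-cocycle $(f_{ijk})$ of functions of weight $1-m$. As $H^2(V,\cO_V)=0$, we can write $f_{ijk}=f_{ij}+f_{jk}+f_{ki}$ for an alternating cochain $(f_{ij})$ of weight $1-m$. Choose lifts $\hat f_{ij}$ of the same weight and, for $i<j$, replace $\phi_{ij}$ by
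\[
\exp(-\hbar^{m-1}\ad\hat f_{ij})\circ\phi_{ij}.
\]
The new automorphisms are equivariant, agree with the old ones modulo~$\hbar^m$, and satisfy the cocycle condition modulo~$\hbar^{m+1}$.

In the limit we obtain a cocycle that still satisfies~(\ref{eqn_first}). Let $\cQ'$ be obtained by regluing $\cQ$ with it. Then $\cA(\cQ')$ is obtained by regluing $\cA(\cQ)$ with the automorphisms induced by the~$\phi_{\alpha\beta}$. Over $T^*(U_\alpha\cap U_\beta)$, the sheaf $\hbar^2\cQ$ has no nonzero sections of weight $\le1$. So~(\ref{eqn_first}) shows that $\phi_{\alpha\beta}$ acts on $\cA_1$ as $a\mapsto g_{\alpha\beta}^\lambda ag_{\alpha\beta}^{-\lambda}$. Since $\cA_1$ generates $\cA(\cQ)$, the same formula holds on all of $\cA(\cQ)$. By~(T3), the class has changed by $\pm\lambda c(\cO(N))$, and we replace $\lambda$ by $-\lambda$ if necessary.
\end{proof}

\subsection{The lifting theorem}

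\begin{theorem}\label{thm_lift}
Let $X$ be a smooth quasi-projective variety satisfying~$(*)$. Then $\gr\cD(X,\cL)=S(X)$ for every line bundle $\cL$ on~$X$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_V} and Theorem~\ref{thm_quant}, the variety $V$ has an even graded quantization~$\cQ$. Apply Lemma~\ref{lemma_twist} with $\cO(N)\simeq\cL^{\otimes2}\otimes\cO(-K_X)$ and $\lambda=\frac12$. By Lemma~\ref{lemma_even}, the resulting quantization satisfies $c(\cA(\cQ'))=c(\cL)$. So $\cA(\cQ')$ is the sheaf of differential operators on $\cL$ by~(T1), and Lemma~\ref{lemma_lift} for $\cQ'$ gives the claim.
\end{proof}

\section{The algebra of differential operators in the spherical case}\label{sec_main}

\begin{theorem}\label{thm_main}
Let $X$ be a spherical variety and let $\cL$ be a reflexive sheaf of rank one on~$X$, for instance $\cL=\cO_X$.
\begin{enumerate}
\item One has $\gr\cD(X,\cL)=S(X)$.
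\item The algebra $\cD(X,\cL)$ is a finitely generated, left and right Noetherian domain of Gelfand--Kirillov dimension $2\dim X$.
\item The algebra $\cD(X,\cL)$ is Auslander--Gorenstein and is a maximal order in its skew field of fractions.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) We may replace $X$ by~$X^\circ$. This variety is smooth, it is quasi-projective by Lemma~\ref{lemma_completion}, and it satisfies $(*)$ by Theorem~\ref{thm_symbols}. So Theorem~\ref{thm_lift} applies.

(b), (c) By (a) and Theorems~\ref{thm_symbols} and~\ref{thm_sympl}(a), the algebra $\gr\cD(X,\cL)$ is a finitely generated normal Gorenstein domain of dimension $2\dim X$. Operators whose symbols generate it also generate $\cD(X,\cL)$, by induction on the order. The other properties pass from the associated graded algebra to the filtered one by standard results; see \cite[\S\S\,1.6, 5.1, 8.6]{MR} and, for the Auslander--Gorenstein property,~\cite{Bj}.
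\end{proof}

\begin{corollary}
Let $\cL_1,\cL_2$ be reflexive sheaves of rank one on a spherical variety~$X$. Then the global differential operators from $\cL_1$ to $\cL_2$ on $X_\reg$ form a finitely generated left $\cD(X,\cL_2)$-module and a finitely generated right $\cD(X,\cL_1)$-module.
\end{corollary}

\begin{proof}
The associated graded module embeds into
\[
\bigoplus_{j\ge0}H^0(X_\reg,\Sym^j\cT_{X_\reg}\otimes\cL_2\otimes\cL_1^{-1}).
\]
By Theorem~\ref{thm_symbols}(a), this is the component of degree $1$ in a finitely generated $\ZZ$-graded algebra whose component of degree $0$ is~$S(X)$. So it is a finitely generated $S(X)$-module, and so are its submodules. The claim now follows from Theorem~\ref{thm_main}(a).
\end{proof}

\begin{remark}
Theorems~\ref{thm_symbols} and~\ref{thm_main} apply in particular to normal affine cones over flag varieties, normal reductive monoids, normalizations of spherical nilpotent orbit closures, and wonderful varieties. Sphericity cannot be weakened to complexity one: the cone over a smooth plane cubic is a normal surface with a nontrivial $\Gm$-action, and Theorem~\ref{thm_main}(b) fails for it~\cite{BGG}.
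\end{remark}

\begin{remark}
Our argument gives no bound on the orders of generators of~$\cD(X)$. It also does not decide whether $\cD(X)$ is simple for affine spherical~$X$, as it is in the toric case~\cite{Mu1}.
\end{remark}

\end{document}
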